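\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\pt}{\partial}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\dtt}{\partial_t\partial_{\bar t}}
\newcommand{\dee}{\partial_\eta\partial_{\bar\eta}}
\newcommand{\we}{\wedge}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem*{Maintheorem*}{Main Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
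\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Negativity of the moduli space of surfaces]{Negativity of the moduli space of canonically polarized surfaces and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The curvature tensor of the Weil-Petersson metric for canonically polarized manifolds of dimension $n\geq 2$ contains a positive term. We show that for surfaces this term is outweighed by the others: the holomorphic sectional curvature is at most $-1/(19\pi^2K^2)$. For every $n\geq 3$ the holomorphic sectional curvature and the Ricci curvature take positive values, already for hypersurfaces.

For surfaces we also define a Teichm\"uller metric in terms of bicanonical sections. We prove that its logarithm is plurisubharmonic, and we give the sharp bound for its holomorphic curvature.

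As an application, the logarithmic cotangent bundle of the base of any effectively parameterized family of canonically polarized surfaces is weakly positive. This answers a question of Viehweg and Zuo for fibers of dimension two. No Torelli theorem is assumed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $f:\cX\to S$ be a holomorphic family of compact manifolds with ample canonical bundle. The $L^2$-product of harmonic Kodaira-Spencer forms, taken with respect to the K\"ahler-Einstein metrics of the fibers, is the generalized Weil-Petersson metric. It is a K\"ahler metric on $S$ if the family is effectively parameterized, i.e.\ if the Kodaira-Spencer map is injective at every point.

For families of curves the holomorphic sectional curvature of this metric is bounded above by a negative constant, and the bisectional curvature is negative \cite{ah,tr,wo}. The first property makes $S$ hyperbolic, and the second makes its cotangent bundle positive. We prove the following for surfaces.

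\begin{Maintheorem*}
Let $f:\cX\to S$ be an effectively parameterized family of canonically polarized surfaces over a connected complex manifold. Denote by $K^2$ the self-intersection number of the canonical class of a fiber.
\begin{itemize}
\item[(i)] The holomorphic sectional curvature of the Weil-Petersson metric is at most $-1/(19\pi^2K^2)$.
\item[(ii)] Suppose that the family is algebraic and that $S=\ol S\setminus D$, where $\ol S$ is a projective manifold and $D$ a simple normal crossings divisor. Then $\Omega^1_{\ol S}(\log D)$ is weakly positive over $S$.
\end{itemize}
\end{Maintheorem*}

Here the fibers have Ricci curvature $-1$, and the curvature of a metric $G\,|dt|^2$ is $-G^{-1}\dtt\log G$. A vector bundle $E$ is \emph{weakly positive} over an open set if, for an ample line bundle $\cH$ and every $a>0$, there is a $b>0$ such that $\Sym^{ab}E\otimes\cH^{b}$ is generated over this set by global sections.

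The curvature of the generalized Weil-Petersson metric was computed by Siu \cite{siu}. In the form given to it by Schumacher \cite{sch93,sch12}, it is the sum of the two negative terms known from curves and a third term, whose harmonic part is positive. The sign of the sum was not known, and in \cite{sch12} it is suspected that no negativity condition holds. A criterion for negativity under a curvature hypothesis on the relative cotangent bundle is due to Wang \cite{wa}.

The known proofs of hyperbolicity go around the positive term. Viehweg and Zuo \cite{vz01,vz03} use the Hodge theory of cyclic coverings. Schumacher \cite{sch12,sch17}, To and Yeung \cite{ty}, Berndtsson, P\u aun and Wang \cite{bpw}, and Deng \cite{deng} work with iterated Kodaira-Spencer maps, from which Finsler metrics are obtained. By part (i), for surfaces the Weil-Petersson metric itself suffices. In higher dimensions it does not.

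\begin{theorem}\label{th:high}
Let $n\geq3$ and $d\geq n+3$. On the moduli space of smooth hypersurfaces of degree $d$ in $\PP^{n+1}$, both the holomorphic sectional curvature and the Ricci curvature of the Weil-Petersson metric take positive values. Such values occur along every general pencil, in the direction of the pencil.
\end{theorem}

For Calabi-Yau threefolds, positive Weil-Petersson curvature has been known since \cite{cogp}.

The proof of part (i) is an estimate on a single fiber. On a surface the third term of the curvature is a quadratic form on sections of $K_X^2$. We compare it with the resolvent $(\Box+1)^{-1}$ on functions, using a fractional power of a holomorphic section as a test section. The estimate has a margin of about five percent.

\medskip

Part (ii) was asked by Viehweg and Zuo \cite[\S1]{vz02} for fibers of any dimension. If the infinitesimal Torelli theorem holds, weak positivity follows from Hodge theory \cite{zuo}. In general Viehweg and Zuo found a big subsheaf in a symmetric power of $\Omega^1_{\ol S}(\log D)$, and Campana and P\u aun \cite{cp} deduced that $K_{\ol S}+D$ is big. Neither these results nor the Finsler metrics above exclude a quotient of negative degree along a curve. For that one has to control a metric on a vector $B$ while moving in an unrelated direction $A$.

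We do this with a second metric. For a form $B=B^\alpha_{\bar\beta}\,\pt_\alpha\,d\bar z^\beta$ on a surface $X$, and a section $q=q(z)(dz^1\we dz^2)^2$ of $K_X^2$, put
$$
\tau(B)=B^\alpha_{\bar\beta}\,\ol{B^\beta_{\bar\alpha}},\qquad
\mu_q=|q(z)|\,dz^1\we dz^2\we d\bar z^1\we d\bar z^2 .
$$
The real function $\tau(B)$ and the measure $\mu_q$ involve no metric. For $\xi\in H^1(X,\cT_X)$ we define
\begin{equation}\label{eq:defT}
h_q(\xi)=\inf_{B\in\xi}\int_X\tau(B)\,\mu_q,\qquad
\|\xi\|_T^2=\sup_{0\neq q\in H^0(X,K_X^2)}\frac{h_q(\xi)}{\int_X\mu_q},
\end{equation}
where $B$ runs through the smooth Dolbeault representatives of $\xi$. We call $\|\cdot\|_T$ the \emph{Teichm\"uller metric}. For a product of two curves, $\|\xi\|_T^2$ is the sum of the squares of the two classical Teichm\"uller norms.

\begin{theorem}\label{th:teich}
For a canonically polarized surface $X$, the function $\|\cdot\|_T$ is a seminorm. It is a norm if $|2K_X|$ contains a smooth curve, in particular if $K^2\geq5$.

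Let $f:\cX\to\Delta$ be a family of such surfaces over a disk, and let $\xi$ be a holomorphic section of $R^1f_*\cT_{\cX/\Delta}$. Then $\|\xi\|_T$ is continuous, and $\log\|\xi\|_T$ is subharmonic or identically $-\infty$. If $\xi$ is the Kodaira-Spencer class of $\pt/\pt t$, then on the set where $\|\xi\|_T>0$ we have, in the sense of distributions,
\begin{equation}\label{eq:holT}
\dtt\log\|\xi\|_T^2\geq\|\xi\|_T^2 .
\end{equation}
\end{theorem}

Equality holds in \eqref{eq:holT} for $C_t\times C_t$, when $C_t$ runs through a Teichm\"uller disk.

The proof uses the Hodge structures of the double coverings defined by $\sqrt q$. For curves the relation between periods and the Teichm\"uller metric is classical (cf.\ \cite{kra}), and the comparison map between deformations of $X$ and the cohomology of a cyclic covering is that of Viehweg and Zuo \cite{vz01}. The new step is to let $q$ vary. The derivative of the comparison map with respect to $q$ controls the curvature term of the wrong sign, and at a maximizing $q$ this derivative satisfies exactly the bound that is needed.

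Combining the two metrics we obtain the following form of part (ii). It holds for all values of $K^2$.

\begin{theorem}\label{th:pos}
Let $f:\cX\to S=\ol S\setminus D$ be an algebraic family of canonically polarized surfaces, with $\ol S$ and $D$ as above.
\begin{itemize}
\item[(a)] Suppose that the open set $S_0\subset S$ where the Kodaira-Spencer map is injective is not empty. Then there is a line bundle $\cM$ on $\ol S$ such that for all $m\geq1$ the bundle $\Sym^m\Omega^1_{\ol S}(\log D)\otimes\cM$ is generated over $S_0$ by global sections.
\item[(b)] If $S$ is a compact curve, then the dual of $R^1f_*\cT_{\cX/S}$ is nef.
\end{itemize}
\end{theorem}

Statement (b) includes obstructed first order deformations, so it also applies to curves in the singular locus of the moduli space. From (a) and \cite{dps} we get:

\begin{corollary}
If a projective manifold $S$ carries an effectively parameterized family of canonically polarized surfaces, then $\Omega^1_S$ is nef. In particular all Schur polynomials in the Chern classes of $\Omega^1_S$ are numerically non-negative, and $(-1)^{\dim S}\chi_{\rm top}(S)\geq0$.
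\end{corollary}

The question of Viehweg and Zuo remains open for fibers of dimension $n\geq3$. We make no claim about the bisectional curvature of the Weil-Petersson metric.

\section{The Weil-Petersson metric and its curvature tensor}\label{se:wp}

Let $X$ be canonically polarized of dimension $n$. Let $\omega=\ii\,g_{\alpha\bar\beta}\,dz^\alpha\we d\bar z^\beta$ be the K\"ahler-Einstein form, so that $\omega=\ddb\log\det(g_{\alpha\bar\beta})$. We set $dV=\omega^n/n!$ and $V=\int_XdV$. For a surface $V=2\pi^2K^2$.

Pointwise norms are denoted by $|\cdot|$, pointwise inner products by a dot, and $L^2$-products by $\langle\cdot,\cdot\rangle$. We write $\Box$ for the $\db$-Laplacian and $H$ for the harmonic projection. On functions $\Box=-g^{\bar\beta\alpha}\pt_\alpha\pt_{\bar\beta}$. The norm $\|\xi\|_{WP}$ of a class $\xi\in H^1(X,\cT_X)$ is the $L^2$-norm of its harmonic representative. On the base of any family it induces a smooth semi-positive hermitian form. Harmonic Kodaira-Spencer forms are symmetric: $A_{\bar\beta\bar\delta}=A_{\bar\delta\bar\beta}$ \cite[\S4]{sch12}.

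\begin{theorem*}[{\cite{siu,sch93}, \cite[\S10.1]{sch12}}]
Let $f:\cX\to\Delta$ be a family of canonically polarized manifolds with $\dim H^1(\cX_t,\cT_{\cX_t})$ constant. On a fiber $X$, let $A$ be the harmonic Kodaira-Spencer form of $\pt/\pt t$, and let $B\in\cA^{0,1}(X,\cT_X)$ be harmonic. Then the curvature of $R^1f_*\cT_{\cX/\Delta}$ is
\begin{equation}\label{eq:curv}
\begin{split}
R(A,\ol A,B,\ol B)={}&-\big\langle(\Box+1)^{-1}|A|^2,|B|^2\big\rangle
-\big\langle(\Box+1)^{-1}(A\cdot\ol B),A\cdot\ol B\big\rangle\\
&-\big\langle(\Box-1)^{-1}(A\we B),A\we B\big\rangle .
\end{split}
\end{equation}
In the expansion of $A\we B\in\cA^{0,2}(X,\Lambda^2\cT_X)$ into eigenforms of $\Box$, only the eigenvalue $0$ and eigenvalues larger than $1$ occur.
\end{theorem*}

For an arbitrary family over $\Delta$ the hypothesis holds outside a discrete set. There, a holomorphic section $\xi$ with harmonic representative $B\neq0$ satisfies
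\begin{equation}\label{eq:sub}
\dtt\log\|\xi\|^2_{WP}\geq-R(A,\ol A,B,\ol B)/\|\xi\|^2_{WP}.
\end{equation}

The normalization of $A\we B$ matters below. For $n=2$, in coordinates that are unitary at a point,
$$
A\we B=\big(A^1_{\bar1}B^2_{\bar2}+A^2_{\bar2}B^1_{\bar1}-A^1_{\bar2}B^2_{\bar1}-A^2_{\bar1}B^1_{\bar2}\big)\,
\pt_1\we\pt_2\otimes d\bar z^1\we d\bar z^2,
$$
and the last factor has length one. As a check, let $A$ and $B$ deform the two factors of a product of curves. Then the second term of \eqref{eq:curv} vanishes and the other two cancel, as they must. In particular
\begin{equation}\label{eq:det}
|A\we A|=2\,|\det(A^\alpha_{\bar\beta})|\leq|A|^2 .
\end{equation}

The function $\tau(B)$ is defined in every dimension. The next lemma shows that the Weil-Petersson norm can be computed from the K\"ahler-Einstein volume form alone. Related descriptions appear in \cite{gst}.

\begin{lemma}\label{le:min}
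Let $A$ be a harmonic Kodaira-Spencer form, and $B=A+\db v$. Then $\|A\|^2\leq\int_X\tau(B)\,dV$.
\end{lemma}

\begin{proof}
Since $A$ is symmetric, $\tau(A)=|A|^2$, and the mixed terms integrate to $2\re\langle\db v,A\rangle=0$. The K\"ahler-Einstein equation gives
$\nabla_\alpha\nabla_{\bar\beta}v^\alpha=\nabla_{\bar\beta}\nabla_\alpha v^\alpha-g_{\alpha\bar\beta}v^\alpha$. Two integrations by parts yield
$$
\int_X\tau(\db v)\,dV=-\int_X\nabla_\alpha\nabla_{\bar\beta}v^\alpha\;\ol{v^\beta}\,dV
=\int_X\big(|\nabla_\alpha v^\alpha|^2+|v|^2\big)\,dV\geq0 . \qedhere
$$
\end{proof}

\section{Estimates for the resolvent and negativity of the curvature}\label{se:res}

In this section $X$ is a canonically polarized surface. We regard sections of $K_X^2$ as $K_X$-valued $(2,0)$-forms. By the Bochner-Kodaira-Nakano identity, $\Box\geq1$ on $K_X$-valued $(2,1)$-forms. Hence all positive eigenvalues of $\Box$ on sections of $K_X^2$ are at least $1$.

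\begin{proposition}\label{pr:res}
Let $F$ be a smooth section of $K_X^2$ that is orthogonal to $\ker(\Box-1)$, and let $\chi\geq|F|$ be a smooth function. Then
$$
-\big\langle(\Box-1)^{-1}F,F\big\rangle\leq\frac{36}{19}\,\big\langle(\Box+1)^{-1}\chi,\chi\big\rangle .
$$
\end{proposition}

We need the Dirichlet integrals of the powers of a holomorphic section.

\begin{lemma}\label{le:pow}
Let $0\neq q\in H^0(X,K_X^2)$, $u=|q|$, and $0<a<1$. Then $u^a$ and $u^{a-1}q$ belong to the Sobolev space $W^{1,2}$. With $I=\int_Xu^{2a}dV$ we have
$$
\|\db u^a\|^2=a\,I,\qquad \|\db(u^{a-1}q)\|^2=\frac{(1-a)^2}{a}\,I .
$$
\end{lemma}

\begin{proof}
Let $w=u^2$. The curvature form of $K_X^2$ is $2\omega$ and $\dim X=2$. So $\Box w=4w-|\nabla q|^2$, and $|\pt w|^2=w|\nabla q|^2$. The equation $\int_X\Box(w+\varepsilon)^a\,dV=0$ becomes
$$
4\int_X(w+\varepsilon)^{a-1}w\,dV=\int_X(w+\varepsilon)^{a-2}(aw+\varepsilon)\,|\nabla q|^2\,dV .
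$$
By Fatou's lemma $w^{a-1}|\nabla q|^2$ is integrable, and this function dominates the integrand on the right. We let $\varepsilon\to0$ and use $|\db\log u|^2=|\nabla q|^2/4w$. This gives
$$
\int_Xu^{2a}\,|\db\log u|^2\,dV=I/a .
$$
The same majorant shows that $(w+\varepsilon)^{a/2}\to u^a$ and $(w+\varepsilon)^{(a-1)/2}q\to u^{a-1}q$ in $W^{1,2}$. Finally $\db u^a=a\,u^a\,\db\log u$ and $\db(u^{a-1}q)=(a-1)u^{a-1}q\,\db\log u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:res}]
Let $F=\sum F_\lambda$ be the expansion into eigensections. The left-hand side is
$$
T=\|HF\|^2-\sum_{\lambda>1}\frac{\|F_\lambda\|^2}{\lambda-1}.
$$
If $HF=0$ there is nothing to prove, so let $HF\neq0$. For every section $\sigma\in W^{1,2}$ with $H\sigma=HF$ we have
\begin{equation}\label{eq:test}
T\leq2\re\langle F,\sigma\rangle-\|\sigma\|^2+\|\db\sigma\|^2 .
\end{equation}
Indeed, the right-hand side equals
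$\|HF\|^2+\sum_{\lambda>1}\big(2\re\langle F_\lambda,\sigma_\lambda\rangle+(\lambda-1)\|\sigma_\lambda\|^2\big)$.

Put $a=4/5$. On the finite dimensional space $H^0(X,K_X^2)$ the function
$$
q\longmapsto\frac1{1+a}\int_X|q|^{1+a}\,dV-\re\langle q,F\rangle
$$
is of class $C^1$ and tends to $+\infty$. At a minimum $q$, the section $\sigma=|q|^{a-1}q$ satisfies $H\sigma=HF$. In particular $q\neq0$. In the notation of Lemma~\ref{le:pow},
$$
\|\sigma\|^2-\|\db\sigma\|^2=\frac{19}{20}\,I,\qquad \|u^a\|^2+\|\db u^a\|^2=\frac95\,I .
$$
Let $\varphi=(\Box+1)^{-1}\chi$ and $J=\langle\varphi,\chi\rangle=\|\varphi\|^2+\|\db\varphi\|^2$. Then
$$
|\langle F,\sigma\rangle|\leq\langle\chi,u^a\rangle=\langle\varphi,u^a\rangle+\langle\db\varphi,\db u^a\rangle\leq\Big(\frac95\,IJ\Big)^{1/2}.
$$
Now \eqref{eq:test} gives
$$
T\leq2\Big(\frac95\,IJ\Big)^{1/2}-\frac{19}{20}\,I\leq\frac95\cdot\frac{20}{19}\,J=\frac{36}{19}\,J . \qedhere
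$$
\end{proof}

\begin{remark}
The holomorphic test section $\sigma=HF$ corresponds to $a=1$ and gives the constant $2$. This would only show that the curvature is non-positive.
\end{remark}

\begin{proof}[Proof of part {\rm(i)} of the Main Theorem]
Consider any family of canonically polarized surfaces over a disk, and a point where \eqref{eq:curv} applies. The conjugate linear Hodge operator from $\cA^{0,2}(X,K_X^{-1})$ to $\cA^{2,0}(X,K_X)$ is a pointwise isometry and commutes with $\Box$. Let $F$ be the image of $A\we A$. By \eqref{eq:det}, Proposition~\ref{pr:res} applies with $\chi=|A|^2$. Hence
$$
R(A,\ol A,A,\ol A)\leq-\Big(2-\frac{36}{19}\Big)\big\langle(\Box+1)^{-1}\chi,\chi\big\rangle
\leq-\frac{2}{19}\,\frac{\|A\|^4}{V}.
$$
In the last step we kept only the constant term in the eigenfunction expansion of $\chi$. By \eqref{eq:sub} the smooth function $G=\|\pt/\pt t\|^2_{WP}$ satisfies
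\begin{equation}\label{eq:holWP}
\dtt\log G\geq\frac{G}{19\pi^2K^2}
\end{equation}
where $G>0$, first outside a discrete set, and then everywhere by continuity. The holomorphic sectional curvature in a given direction is the maximum of the curvatures of the disks tangent to it. The claim follows.
\end{proof}

\section{Double coverings and the Teichm\"uller metric}\label{se:teich}

\subsection{The forms $h_q$ as Hodge norms}
Let $X$ be a canonically polarized surface and $0\neq q\in H^0(X,K_X^2)$. The equation $y^2=q$ defines a double covering of $X$ in the total space of $K_X$. Let $\pi:Z\to X$ be obtained by desingularizing it, with no change over $\{q\neq0\}$, in such a way that the involution $y\mapsto-y$ lifts. The surface $Z$ is connected unless $q$ is a square.

The curve $\Gamma=\pi^{-1}\{q=0\}$ supports an invariant ample divisor. We fix an invariant K\"ahler metric in its class. Every class in $H^2(Z,\C)$ that has degree zero on all components of $\Gamma$ is then primitive. Its Hodge norm is given by $\int c\we\bar c$ on the components of type $(2,0)$ and $(0,2)$, and by $-\int c\we\bar c$ on the component of type $(1,1)$.

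On $Z$ we have the holomorphic form $\Omega=y\,\pi^*(dz^1\we dz^2)$. Its contraction with a $\db$-closed form $B\in\cA^{0,1}(X,\cT_X)$ is the smooth, $\db$-closed, anti-invariant form
$$
\beta_B=y\,\pi^*\big(B^1_{\bar\gamma}\,d\bar z^\gamma\we dz^2+dz^1\we B^2_{\bar\gamma}\,d\bar z^\gamma\big).
$$
This defines a linear map
$$
\rho_q:H^1(X,\cT_X)\to H^{1,1}(Z),\qquad[B]\mapsto[\beta_B].
$$
Since $y$ vanishes on $\Gamma$, the classes $\rho_q(\xi)$ have degree zero on its components. A computation in coordinates gives
\begin{equation}\label{eq:forms}
\begin{gathered}
\Omega\we\ol\Omega=\pi^*\mu_q,\qquad
\beta_B\we\ol{\beta_B}=-\pi^*\big(\tau(B)\mu_q\big),\\
\beta_A\we\beta_B=-\pi^*\big(q\,(A\we B)\big),
\end{gathered}
\end{equation}
where $q\,(A\we B)$ denotes the $(2,2)$-form obtained by contraction.

We will use the usual logarithmic cut-off functions $\kappa_\nu:Z\to[0,1]$. They are smooth functions of $|q|$, they equal $1$ near $\Gamma$, their supports shrink to $\Gamma$, and $\|d\kappa_\nu\|_{L^2(Z)}\to0$.

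\begin{lemma}\label{le:hodge}
We have $2h_q(\xi)=\|\rho_q(\xi)\|^2$. In particular $h_q$ is a semi-positive hermitian form. It is positive definite if the divisor of $q$ is smooth.
\end{lemma}

\begin{proof}
Let $B\in\xi$. Write $\beta_B=\beta_0+\db w$, where $\beta_0$ is harmonic and $w$ is an anti-invariant $(1,0)$-form. By Stokes' theorem
$$
0=\int_Zdw\we d\ol w=\int_Z\pt w\we\ol{\pt w}+\int_Z\db w\we\ol{\db w}.
$$
Together with \eqref{eq:forms} this gives
\begin{equation}\label{eq:pyth}
2\int_X\tau(B)\,\mu_q=\|\rho_q(\xi)\|^2+\|\pt w\|^2_{L^2}.
\end{equation}
The form $(1-\kappa_\nu)w$ is the contraction of $\Omega$ with a smooth vector field $v_\nu$ on $X$. Replacing $B$ by $B-\db v_\nu$ replaces $w$ by $\kappa_\nu w$, and $\|\pt(\kappa_\nu w)\|_{L^2}\to0$. This proves the formula.

Let the divisor $C$ of $q$ be smooth, and let $Z$ be the double covering itself. The anti-invariant part of $\pi_*\Omega^1_Z$ is $\Omega^1_X(\log C)\otimes K_X^{-1}$ (cf.\ \cite[\S3]{ev}). The map $\rho_q$ is induced by the inclusion of $\cT_X=\Omega^1_X\otimes K_X^{-1}$ into this sheaf. The cokernel $K_X^{-1}|_C$ has no sections, so $\rho_q$ is injective.
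\end{proof}

Since $\|\xi\|_T^2\leq\sup_X\tau(B)$ for any $B\in\xi$, it follows that $\|\cdot\|_T$ is a finite seminorm. For $K^2\geq5$ the system $|2K_X|$ is free of base points \cite{reider}, so it has a smooth member. This proves the first part of Theorem~\ref{th:teich}.

\subsection{Continuity}

\begin{lemma}\label{le:cont}
Let $X_j\to X$ be fibers of a family of canonically polarized surfaces, identified by a differentiable trivialization. Let $q_j\to q\neq0$ be holomorphic bicanonical sections. Let $B_j\to B$ be smooth $\db$-closed $(0,1)$-forms with values in the tangent bundles, the convergence being uniform. Then $h_{q_j}([B_j])\to h_q([B])$.
\end{lemma}

\begin{proof}
Any vector field $v$ on $X$ extends smoothly to the nearby fibers, and $B_j+\db v\to B+\db v$. So \eqref{eq:defT} gives $\limsup h_{q_j}([B_j])\leq h_q([B])$.

For the converse put $\rho=\rho_q([B])$ and $\rho_j=\rho_{q_j}([B_j])$. These classes are represented by closed forms $\beta_B+\pt w$ and $\beta_{B_j}+\pt w_j$. By \eqref{eq:pyth} the $L^2$-norms of $\pt w$ and of all $\pt w_j$ are bounded by a constant $C$.

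The class $\rho$ restricts to zero on a neighborhood that retracts onto $\Gamma$. There its harmonic representative can be written as $\beta_0=d\alpha$. Given $\varepsilon>0$, let $\gamma=\beta_0-d(\kappa_\nu\alpha)$ with $\nu$ large. Then $\gamma$ is closed, represents $\rho$, has compact support in $Z\setminus\Gamma$, and satisfies $\|\gamma-\beta_0\|_{L^2}<\varepsilon$.

For large $j$, multiplication of $y$ by $\sqrt{q_j/q}$ identifies a neighborhood of the support of $\gamma$ with an open subset of $Z_j\setminus\Gamma_j$. So $\gamma$ becomes a closed form $\gamma_j$ on $Z_j$, and its class $c_j$ is primitive. The $L^2$-norms of forms of type $(2,0)$ and $(0,2)$ do not depend on a metric. As $\beta_0$ is of type $(1,1)$, for large $j$ we have
$$
\|\gamma_j^{2,0}\|^2_{L^2}+\|\gamma_j^{0,2}\|^2_{L^2}<\varepsilon^2 .
$$
The Hodge components $c_j^{2,0}$ and $c_j^{0,2}$ are the harmonic projections of these two forms. Hence
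$$
\|c_j^{1,1}\|^2=-\int_{Z_j}\gamma_j\we\ol{\gamma_j}+\|c_j^{2,0}\|^2+\|c_j^{0,2}\|^2\leq\|\rho\|^2+\varepsilon^2 .
$$
On the other hand
$$
\|\rho_j\|\,\|c_j^{1,1}\|\geq\Big|\int_{Z_j}(\beta_{B_j}+\pt w_j)\we\ol{\gamma_j}\Big|
\geq\Big|\int_{Z_j}\beta_{B_j}\we\ol{\gamma_j}\Big|-C\varepsilon .
$$
The last integral converges to $\int_Z\beta_B\we\ol\gamma$, whose absolute value is at least $\|\rho\|^2-C\varepsilon$. Thus
$$
\liminf\|\rho_j\|\cdot(\|\rho\|^2+\varepsilon^2)^{1/2}\geq\|\rho\|^2-2C\varepsilon ,
$$
and we let $\varepsilon\to0$.
\end{proof}

The sheaf $f_*\cK_{\cX/S}^2$ is locally free and compatible with base change. So the supremum in \eqref{eq:defT} is taken over the fibers of a projective bundle. Local sections of $R^1f_*\cT_{\cX/S}$ are represented by smooth forms on the total space. Therefore $\|\xi\|_T$ is continuous for every such section $\xi$, and likewise $\|\cdot\|_T$ induces a continuous function on the tangent bundle of $S$.

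The remaining statements of Theorem~\ref{th:teich} will be proved in Section~\ref{se:levi}.

\begin{remark}\label{re:prod}
Let $X=C_1\times C_2$ and $\xi=(\xi_1,\xi_2)$. The classical Teichm\"uller norm of $\xi_i$ is
$$
\|\xi_i\|=\inf_{B_i\in\xi_i}\sup|B_i|=\sup_{q_i}\Big|\int B_iq_i\Big|\Big/\!\int|q_i| .
$$
From $\tau(B_1+B_2)=|B_1|^2+|B_2|^2$ we get $\|\xi\|_T^2\leq\|\xi_1\|^2+\|\xi_2\|^2$. For $q=q_1\otimes q_2$, the pull-back of $\rho_q(\xi)$ to the product of the two double coverings is the orthogonal sum
$$
[B_1\sqrt{q_1}]\otimes\sqrt{q_2}+\sqrt{q_1}\otimes[B_2\sqrt{q_2}].
$$
Pairing $[B_i\sqrt{q_i}]$ with $\sqrt{q_i}$ gives the opposite inequality. If $C_1=C_2$ runs through a Teichm\"uller disk, then $\|\pt/\pt t\|_T^2=2(1-|t|^2)^{-2}$, and \eqref{eq:holT} is an equality.
\end{remark}

\section{Positivity of the logarithmic cotangent bundle}\label{se:pos}

In this section we deduce Theorem~\ref{th:pos} from Theorem~\ref{th:teich}. For small $K^2$ we have not shown that $\|\cdot\|_T$ is definite. So for $\delta>0$ we put
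$$
N_\delta(\xi)=\max\big(\|\xi\|_T^2,\ \delta\,\|\xi\|_{WP}^2\big).
$$
The point is that the positive term in \eqref{eq:curv} is small wherever the second entry of the maximum matters.

\begin{lemma}\label{le:max}
Let $f:\cX\to\Delta$ be a family of canonically polarized surfaces with $\dim H^1(\cX_t,\cT_{\cX_t})$ constant, and let $\xi\not\equiv0$ be a holomorphic section of $R^1f_*\cT_{\cX/\Delta}$. Then, in the sense of distributions,
$$
\dtt\log N_\delta(\xi)\geq-2\delta V\,\|\pt/\pt t\|_T^2 .
$$
\end{lemma}

\begin{proof}
Let $A$ and $B$ be the harmonic representatives of the Kodaira-Spencer class and of $\xi$. By \eqref{eq:forms} and Lemma~\ref{le:hodge}, every $q\in H^0(X,K_X^2)$ satisfies
$$
\Big|\int_Xq\,(A\we B)\Big|\leq\frac12\,\|\rho_q(A)\|\,\|\rho_q(B)\|\leq\|A\|_T\|B\|_T\int_X\mu_q ,
$$
and $\int_X\mu_q\leq V^{1/2}\|q\|_{L^2}$. By Serre duality this means that
$$
\|H(A\we B)\|^2\leq V\,\|A\|_T^2\,\|B\|_T^2 .
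$$
The operator $(\Box+1)^{-1}$ is positive and preserves non-negative functions. So $\|H(A\we B)\|^2$ is the only positive contribution to \eqref{eq:curv}, and \eqref{eq:sub} gives
$$
\dtt\log\|\xi\|^2_{WP}\geq-V\,\|A\|_T^2\,\|\xi\|_T^2/\|\xi\|^2_{WP}.
$$
On the open set where $\|\xi\|_T^2<2\delta\|\xi\|_{WP}^2$, the logarithms of both entries of $N_\delta$ therefore satisfy the required inequality, and so does their maximum. On the open set where $\|\xi\|_T^2>\delta\|\xi\|_{WP}^2$, the function $\log N_\delta(\xi)$ is subharmonic by Theorem~\ref{th:teich}. The remaining points are isolated zeros of $\xi$, and the inequality extends across them.
\end{proof}

If $\dim H^1(\cX_t,\cT_{\cX_t})$ jumps, then $N_\delta(\xi)$ is still locally bounded, because $\xi$ has a smooth family of representatives. Hence the inequality extends across the jumping points as well.

\begin{proof}[Proof of Theorem~\ref{th:pos}]
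(b) Let $\cL\subset R^1f_*\cT_{\cX/S}$ be an invertible subsheaf. Then $N_\delta$ is a singular hermitian metric on $\cL$, and Lemma~\ref{le:max} gives
$$
2\pi\deg\cL\leq2\delta V\int_S\|\pt/\pt t\|_T^2\;\ii\,dt\we d\bar t
$$
for all $\delta>0$. So $\deg\cL\leq0$. The same holds after any finite base change. On a curve the torsion of a coherent sheaf is a direct summand, and the claim follows.

(a) Let $r=\dim S$. Let $\cH$ be a very ample line bundle on $\ol S$, with a metric of positive curvature $\omega_\cH$. Let the sections $s_j$ define the components of $D$, and choose metrics with $|s_j|^2<1/e$. Put
$$
\psi=-\sum_j\log(-\log|s_j|^2)\leq0 .
$$
For large $C_0$ the form $\omega_P=C_0\,\omega_\cH+\ddb\psi$ is a K\"ahler form of Poincar\'e type on $S$.

By \eqref{eq:holT}, \eqref{eq:holWP} and the Ahlfors-Schwarz lemma, both $\|\cdot\|_T$ and $\|\cdot\|_{WP}$ are bounded by a multiple of the Kobayashi metric of $S$. Using finitely many charts $(\Delta^*)^k\times\Delta^{r-k}$, we find a constant $C_1$ with
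\begin{equation}\label{eq:schwarz}
\|\cdot\|_T^2+\|\cdot\|_{WP}^2\leq C_1\,|\cdot|^2_{\omega_P}\quad\text{on }\cT_S .
\end{equation}

Put $\varepsilon=2\delta VC_1$, and consider the function $\log N_\delta+\varepsilon\psi$ on the total space of $\cT_S$. It is continuous with values in $[-\infty,\infty)$. A holomorphic disk in this total space gives a family over $\Delta$ together with a holomorphic section $\xi$. So by Lemma~\ref{le:max} and \eqref{eq:schwarz} the function is $\varepsilon C_0\,\omega_\cH$-plurisubharmonic. By \eqref{eq:schwarz} it is locally bounded above on the total space of $\cT_{\ol S}(-\log D)$, and hence it extends across $D$.

Let $p:\PP\to\ol S$ be the bundle of lines in $\cT_{\ol S}(-\log D)$. We have constructed a singular hermitian metric on $\cO_\PP(1)$ that is finite and continuous over $S_0$, and whose curvature is at least $-\varepsilon C_0\,p^*\omega_\cH$. Given $m$, choose $\delta$ so small that $(m+r)\varepsilon C_0\leq1$. Then
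$$
\cL=\cO_\PP(m+r)\otimes p^*\cH
$$
carries a singular metric of semi-positive curvature that is finite and continuous over $S_0$.

Let $x\in S_0$. Choose $r$ general sections of $\cH$ that vanish at $x$. They meet transversally in a finite subset of $S_0$. By the Ohsawa-Takegoshi-Manivel theorem \cite{dem}, every section of $K_\PP\otimes\cL\otimes p^*\cH^{r+1}$ on the preimage of this finite set extends to $\PP$. (This way of passing from metrics to weak positivity is taken from \cite{pt}.) Since $K_\PP=\cO_\PP(-r)\otimes p^*K_{\ol S}^2(D)$, it follows that
$$
\Sym^m\Omega^1_{\ol S}(\log D)\otimes\cM,\qquad\cM=K_{\ol S}^2(D)\otimes\cH^{r+2},
$$
is generated at $x$ by global sections.
\end{proof}

Part (ii) of the Main Theorem follows, because $\cH^b\otimes\cM^{-1}$ is globally generated for every ample $\cH$ and all large $b$.

\section{Degenerating families of dimension at least three}\label{se:high}

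Let $n\geq3$ and $d\geq n+3$. The Kuranishi space of a smooth hypersurface $X\subset\PP^{n+1}$ of degree $d$ is smooth. Its tangent space $H^1(X,\cT_X)$ is the part of degree $d$ of the Jacobian ring.

Consider a general pencil $X_t=\{P_t=0\}$, where $P_t=P_0+tP_\infty$. It is a Lefschetz pencil, the members $X_0$ and $X_\infty$ are smooth, and $P_\infty$ does not lie in the Jacobian ideal of $P_0$. Let $U\subset\PP^1$ parameterize the smooth members. For a form $P$ of degree $d$, let $\xi_P(t)\in H^1(X_t,\cT_{X_t})$ be the class of the deformation $P_t+\varepsilon P$. Then $\xi_P$ is a holomorphic section of $R^1f_*\cT_{\cX/U}$, and dividing the equation by $t$ shows that it vanishes at $t=\infty$.

\begin{proposition}\label{pr:node}
Near a singular value $t_0$ we have $\|\xi_P(t)\|_{WP}^2=O\big(\log|t-t_0|^{-1}\big)$ if $n=3$, and $\|\xi_P(t)\|_{WP}^2=O(1)$ if $n\geq4$.
\end{proposition}

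\begin{proof}
All constants will be independent of $t$. In homogeneous coordinates $x$ put $\ell=|\nabla P_t(x)|/|x|^{d-1}$. This is a bounded function on $X_t$. Let $\omega_0=(d-n-2)\ddb\log|x|^2$. By the adjunction formula, the volume form $\ell^{-2}\omega_0^n$ on $X_t$ has Ricci form $-\omega_0$. So the K\"ahler-Einstein form is $\omega=\omega_0+\ddb\phi$, where
$$
\omega^n=e^\phi\,\ell^{-2}\,\omega_0^n .
$$
At a maximum of $\phi$ we have $e^\phi\leq\ell^2\leq C$. This is the $C^0$-estimate used in \cite[\S7]{sch12}, and it gives $dV\leq C\ell^{-2}\omega_0^n$.

The vector field $v=-P\,\ol{\nabla P_t}/|\nabla P_t|^2$ along $X_t$ is a smooth lift of the normal field of the deformation. So $B=\db v$ represents $\xi_P(t)$, and $|\tau(B)|\leq|B|^2_{\omega_0}\leq C\ell^{-4}$. By Lemma~\ref{le:min},
$$
\|\xi_P(t)\|^2_{WP}\leq C\int_{X_t}\ell^{-6}\,\omega_0^n .
$$
Away from the node of $X_{t_0}$ the integrand is bounded. Let $z$ be affine coordinates centered at the node, which is a non-degenerate critical point of $-P_0/P_\infty$. Near the node, on $X_t$, we have $\ell\geq c|z|$ and $|z|^2\geq c|t-t_0|$. The volume of $X_t\cap\{|z|\leq2^{-j}\}$ is at most $C\,2^{-2nj}$. Hence the integral is bounded by
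$$
C+C\sum_j2^{-(2n-6)j},
$$
where the sum is taken over the $j\geq0$ with $4^{-j}\geq c|t-t_0|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:high}]
The section $\xi_{P_\infty}$ is the Kodaira-Spencer class of $\pt/\pt t$. Suppose that the holomorphic sectional curvature in the direction of the pencil is nowhere positive. Then $\log\|\xi_{P_\infty}\|^2_{WP}$ is subharmonic on $U$ by \eqref{eq:sub}. By Proposition~\ref{pr:node} it is at most $o(\log|t-t_0|^{-1})$ at each puncture. So it extends subharmonically to $\PP^1$ and is constant. But it is finite at $0$ and equals $-\infty$ at $\infty$, which is a contradiction.

For the Ricci curvature, choose forms of degree $d$ whose sections $\xi_1,\dots,\xi_m$ give a basis at $t=0$. The Ricci curvature in the direction of the pencil is $-\dtt\log\det\langle\xi_i,\xi_j\rangle_{WP}$. The same argument applies to this determinant.
\end{proof}

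\begin{remark}
For $n=2$ the same sum is of order $|t-t_0|^{-1}$. A singularity of this size is not removable, so there is no conflict with the Main Theorem.
\end{remark}

\section{Computation of the Levi form}\label{se:levi}

We complete the proof of Theorem~\ref{th:teich}. Let $f:\cX\to\Delta$ and $\xi$ be as in its statement. Let $A$ and $B$ represent the Kodaira-Spencer class of $\pt/\pt t$ and the class $\xi$. The assertions are local, so we may shrink $\Delta$ around any given point.

\subsection{Setup}
Let $q_0,\dots,q_m$ be a frame of $f_*\cK_{\cX/\Delta}^2$, and write $q=\sum a_iq_i$ for $[a]\in\PP^m$. On each fiber $h^0(K^2_X)=K^2+\chi(\cO_X)\geq2$ and $h^0(K_X^2)\geq2h^0(K_X)-1$. So $h^0(K_X^2)>h^0(K_X)$, and the general $q$ is not a square.

The equation $y^2=a_0q$ defines a double covering of $\cX\times\PP^m$. Let $\cZ$ be an equivariant projective desingularization that is an isomorphism over its smooth locus. By generic smoothness there is a nowhere dense analytic subset of $\Delta\times\PP^m$ outside of which $\cZ\to\Delta\times\PP^m$ is smooth, and its fibers are connected surfaces $Z$ as in Section~\ref{se:teich}. After shrinking $\Delta$, this subset is contained in the zero set of a homogeneous polynomial $p(t,a)\not\equiv0$ with holomorphic coefficients, of some degree $d$. We take $p$ divisible by $a_0$ and put
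$$
Y=\{p\neq0\}\subset\Delta\times\PP^m .
$$
On $Y$ we set $a_0=1$ and use the coordinates $t,a_1,\dots,a_m$. An index $i$ stands for $\pt/\pt a_i$. Tangent vectors $\eta$ with $dt(\eta)=0$ are called \emph{vertical}.

The anti-invariant parts of the spaces $H^2(Z,\C)$ form a variation of Hodge structure $E^{2,0}\oplus E^{1,1}\oplus E^{0,2}$ on $Y$. They are orthogonal to an invariant K\"ahler class, so the cup product $Q$ is a polarization. The $(1,0)$-part of the Gauss-Manin connection is $\nabla=D'+\theta$, where $D'$ is the $(1,0)$-part of the Chern connection of the Hodge metric, and $\theta$ is the Higgs field. By Griffiths' curvature formula \cite{gr}, a non-vanishing holomorphic section $v$ of a Hodge bundle satisfies
\begin{equation}\label{eq:griff}
\dee\log\|v\|^2=\frac{\|(D'_\eta v)^\perp\|^2+\|\theta_\eta^*v\|^2-\|\theta_\eta v\|^2}{\|v\|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $v$.

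We have holomorphic sections $\Omega$ of $E^{2,0}$ and $e=\rho_q(\xi)$ of $E^{1,1}$. The function
$$
G=h_q(\xi)\Big/\!\int\mu_q
$$
is continuous on $\Delta\times\PP^m$ by Lemma~\ref{le:cont}. Its maximum on each fiber is $\|\xi\|_T^2$. On $Y$ it equals $\|e\|^2/\|\Omega\|^2$ by Lemma~\ref{le:hodge}.

\subsection{Derivatives with respect to $q$}

\begin{lemma}\label{le:gm}
On $Y$ the following holds.
\begin{itemize}
\item[(i)] The forms $\Omega_i=(q_i/2q)\,\Omega$ are holomorphic, and $\nabla_i\Omega=\Omega_i$. Together with $\Omega$ they are a frame of $E^{2,0}$.
\item[(ii)] $\theta_i\Omega=0$ and $\theta_ie=0$.
\item[(iii)] $\theta_t\Omega=\pm\rho_q(A)$. For all $q'\in H^0(\cX_t,K^2_{\cX_t})$ we have
$$
Q\big(\theta_te,(q'/q)\,\Omega\big)=\lambda_t(q'),
$$
where the linear form $\lambda_t$ does not depend on $q$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For fixed $t$, the expression $\widetilde\Omega=y\,\pi^*(dz^1\we dz^2)$ is a holomorphic $2$-form on the total space of the family of coverings of $\cX_t$. The class $\nabla_i\Omega$ is represented by the contraction of $d\widetilde\Omega$ with a smooth lift of $\pt/\pt a_i$, restricted to $Z$. This is a smooth form. Where $q\neq0$ we have
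$$
d\widetilde\Omega=\sum_i da_i\we\frac{q_i}{2q}\,\widetilde\Omega ,
$$
so there the form equals $\Omega_i$. Hence $\Omega_i$ is holomorphic on $Z$ and represents $\nabla_i\Omega$.

Conversely, an anti-invariant holomorphic $2$-form on $Z$ can be written as $(q'/q)\Omega$, with $q'$ a holomorphic bicanonical section on $\{q\neq0\}$. The form is square integrable, so $|q'(z)|^2/|q(z)|$ is locally integrable. Thus $q'$ is locally square integrable and extends to $\cX_t$.

(ii), (iii) This is the comparison of Higgs fields from \cite{vz01}. Pull-back to $\cZ$, followed by multiplication with $y$, maps $\Omega^k_\cX\otimes\cK_{\cX/\Delta}^{-1}$ to $\Omega^k_\cZ$. It respects the filtrations by the number of differentials coming from $\Delta$ and from $Y$. Hence the induced maps on cohomology commute with the connecting homomorphisms.

On the side of $\cZ$ the connecting homomorphism is $\theta$. On the side of $\cX$, where $\Omega^k_{\cX/\Delta}\otimes\cK^{-1}_{\cX/\Delta}=\Lambda^{2-k}\cT_{\cX/\Delta}$, it is the product with $A\,dt$, up to a sign. Therefore
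$$
\theta\Omega=\pm\rho_q(A)\,dt,\qquad\theta e=\pm[y\,\pi^*(A\we B)]\,dt .
$$
This gives (ii), and (iii) with $\lambda_t(q')=\pm2\int_{\cX_t}q'\,(A\we B)$. The signs depend only on conventions.
\end{proof}

By (i), at each point of $Y$ there is a unique linear map
$$
L:E^{2,0}\to E^{1,1}\quad\text{with}\quad L\Omega=e,\quad L\Omega_i=D'_ie .
$$
The next statement bounds the term of the wrong sign in \eqref{eq:griff}. It is here that we need fibers of dimension two.

\begin{proposition}\label{pr:key}
For all $\sigma\in E^{2,0}$ we have $Q(\theta_te,\sigma)=-Q(L\sigma,\theta_t\Omega)$. In particular
\begin{equation}\label{eq:key}
\|\theta_te\|\leq\|L\|\cdot\|\theta_t\Omega\| ,
\end{equation}
where $\|L\|$ is the operator norm.
\end{proposition}

\begin{proof}
We regard $e$ as a smooth section of the flat bundle. For reasons of type $Q(e,\Omega)=0$ and $Q(e,\Omega_i)=0$. Differentiating with respect to $t$ and using Lemma~\ref{le:gm}(iii), we get
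\begin{align}
Q(e,\nabla_t\Omega)&=-Q(\theta_te,\Omega)=-\lambda_t(q),\label{eq:a}\\
Q(e,\nabla_t\Omega_i)&=-Q(\theta_te,\Omega_i)=-\tfrac12\lambda_t(q_i).\label{eq:b}
\end{align}
Equation \eqref{eq:a} is the claim for $\sigma=\Omega$. We differentiate it with respect to $a_i$. Since $\nabla_ie=D'_ie$ and $\nabla_i\nabla_t\Omega=\nabla_t\Omega_i$, this gives
$$
Q(D'_ie,\theta_t\Omega)+Q(e,\nabla_t\Omega_i)=-\lambda_t(q_i).
$$
With \eqref{eq:b} we obtain $Q(D'_ie,\theta_t\Omega)=-\frac12\lambda_t(q_i)=-Q(\theta_te,\Omega_i)$. This is the claim for $\sigma=\Omega_i$. The inequality follows, because $Q$ identifies $E^{0,2}$ and $E^{1,1}$ isometrically with the duals of $E^{2,0}$ and $E^{1,1}$.
\end{proof}

\subsection{The maximum principle}

\begin{proof}[End of the proof of Theorem~\ref{th:teich}]
Put $\Phi=\|\xi\|_T^2$. Let $\Phi(t_0)>0$, and let $\psi$ be a smooth function near $t_0$ with $\log\Phi\leq\psi$ and equality at $t_0$. We will show that
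\begin{equation}\label{eq:visc}
\dtt\psi(t_0)\geq0,\qquad\text{and}\qquad\dtt\psi(t_0)\geq\Phi(t_0)\ \text{ if }\xi=[A].
\end{equation}
As $\Phi$ is continuous, the remaining assertions then follow from the characterization of subharmonic functions by upper test functions.

After adding $|t-t_0|^4$ to $\psi$, we may assume that on a closed disk $\Delta'$ around $t_0$ equality holds only at $t_0$. Then
$$
W=G\,e^{-\psi}
$$
is continuous on $\Delta'\times\PP^m$. Its maximum is $1$ and is attained only over $t_0$. It need not be attained in $Y$, so we add a barrier. The function
$$
b=\log\Big(|p|^{1/d}\Big/\!\int\mu_q\Big)
$$
is well defined, upper semi-continuous and bounded above on $\Delta'\times\PP^m$. It equals $-\infty$ exactly outside $Y$. On $Y$ we have $\pt\db b=-\pt\db\log\|\Omega\|^2$.

Fix $k>1$. For $\varepsilon>0$ the function $W^k+\varepsilon b$ attains its maximum at a point $x_\varepsilon\in Y$. Since $Y$ is dense, $W(x_\varepsilon)\to1$ as $\varepsilon\to0$. So the $t$-coordinate of $x_\varepsilon$ tends to $t_0$, and $G(x_\varepsilon)\to\Phi(t_0)$. For small $\varepsilon$ the maximum is interior, and
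$$
\varepsilon'=\frac{\varepsilon}{k\,W(x_\varepsilon)^k}\leq\frac1{k-1}.
$$
The Levi form of $W^k+\varepsilon b$ at $x_\varepsilon$ is non-positive. This means that for all tangent vectors $\eta$ at $x_\varepsilon$
\begin{equation}\label{eq:levi}
\dee\log\|e\|^2+k\,|\pt_\eta\log W|^2\leq(1+\varepsilon')\,\dee\log\|\Omega\|^2+\dee\psi .
\end{equation}

\emph{Vertical directions.} Let $\sigma\in E^{2,0}$ be orthogonal to $\Omega$. By Lemma~\ref{le:gm}(i) there are a vertical vector $\eta$ and a number $c$ with $D'_\eta\Omega=c\,\Omega+\sigma$. Then $L\sigma=D'_\eta e-c\,e$. Write $L\sigma=\zeta e+e'$ with $e'\perp e$. Then
$$
e'=(D'_\eta e)^\perp,\qquad\zeta=\pt_\eta\log\|e\|^2-\pt_\eta\log\|\Omega\|^2=\pt_\eta\log W .
$$
Since $\theta_\eta\Omega=0$ and $\theta_\eta e=0$, formulas \eqref{eq:griff} and \eqref{eq:levi} give
$$
\|e'\|^2+k\,|\zeta|^2\|e\|^2\leq(1+\varepsilon')\,G\,\|\sigma\|^2 .
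$$
For $z\in\C$ we have $|z+\zeta|^2\leq\frac k{k-1}|z|^2+k|\zeta|^2$. Hence
$$
\|L(z\Omega+\sigma)\|^2=|z+\zeta|^2\|e\|^2+\|e'\|^2\leq\frac k{k-1}\,G\,\|z\Omega+\sigma\|^2 .
$$
So $\|L\|^2\leq\frac k{k-1}G$, and by \eqref{eq:key}
\begin{equation}\label{eq:bound}
\frac{\|\theta_te\|^2}{\|e\|^2}\leq\frac k{k-1}\,\frac{\|\theta_t\Omega\|^2}{\|\Omega\|^2}.
\end{equation}

\emph{The horizontal direction.} By Lemma~\ref{le:gm}(i) there is a vector $\eta$ with $dt(\eta)=1$ and $(D'_\eta\Omega)^\perp=0$. By (ii) of that lemma, $\theta_\eta\Omega=\theta_t\Omega$ and $\theta_\eta e=\theta_te$. Now \eqref{eq:griff}, \eqref{eq:levi} and \eqref{eq:bound} give
$$
\dtt\psi\geq\frac{\|\theta_\eta^*e\|^2-\|\theta_te\|^2}{\|e\|^2}+\frac{\|\theta_t\Omega\|^2}{\|\Omega\|^2}
\geq\frac{\|\theta_\eta^*e\|^2}{\|e\|^2}-\frac1{k-1}\,\frac{\|\theta_t\Omega\|^2}{\|\Omega\|^2}.
$$
We have $\theta_t\Omega=\pm\rho_q(A)$, and $\|\theta_\eta^*e\|\,\|\Omega\|\geq|\langle e,\theta_\eta\Omega\rangle|$. Therefore at $x_\varepsilon$
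$$
\dtt\psi\geq\frac{|\langle e,\rho_q(A)\rangle|^2}{\|e\|^2\,\|\Omega\|^2}-\frac{\|A\|_T^2}{k-1}.
$$
The first term on the right is non-negative, and for $\xi=[A]$ it equals $G(x_\varepsilon)$. The function $\|A\|_T$ is bounded on $\Delta'$. We let $\varepsilon\to0$ and then $k\to\infty$, and obtain \eqref{eq:visc}.
\end{proof}

\begin{thebibliography}{COGP}

\bibitem[A]{ah} L.~Ahlfors, \emph{Curvature properties of Teichm\"uller's space}, J. Analyse Math. \textbf{9} (1961), 161--176.

\bibitem[BPW]{bpw} B.~Berndtsson, M.~P\u aun, X.~Wang, \emph{Algebraic fiber spaces and curvature of higher direct images}, J. Inst. Math. Jussieu \textbf{21} (2022); arXiv:1704.02279.

\bibitem[CP]{cp} F.~Campana, M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.

\bibitem[COGP]{cogp} P.~Candelas, X.~de la Ossa, P.~Green, L.~Parkes, \emph{A pair of Calabi-Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B \textbf{359} (1991), 21--74.

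\bibitem[Dem]{dem} J.-P.~Demailly, \emph{On the Ohsawa-Takegoshi-Manivel $L^2$ extension theorem}, Complex analysis and geometry (Paris, 1997), Progr. Math. \textbf{188}, Birkh\"auser, 2000, 47--82.

\bibitem[DPS]{dps} J.-P.~Demailly, Th.~Peternell, M.~Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. \textbf{3} (1994), 295--345.

\bibitem[Den]{deng} Y.~Deng, \emph{On the hyperbolicity of base spaces for maximally variational families of smooth projective varieties}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem[EV]{ev} H.~Esnault, E.~Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar \textbf{20}, Birkh\"auser, 1992.

\bibitem[GST]{gst} O.~Garc\'ia-Prada, D.~Salamon, S.~Trautwein, \emph{Complex structures, moment maps, and the Ricci form}, Asian J. Math. \textbf{24} (2020).

\bibitem[G]{gr} Ph.~Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES \textbf{38} (1970), 125--180.

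\bibitem[K]{kra} I.~Kra, \emph{The Carath\'eodory metric on abelian Teichm\"uller disks}, J. Analyse Math. \textbf{40} (1981), 129--143.

\bibitem[PT]{pt} M.~P\u aun, S.~Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. \textbf{27} (2018), 211--272.

\bibitem[R]{reider} I.~Reider, \emph{Vector bundles of rank 2 and linear systems on algebraic surfaces}, Ann. of Math. \textbf{127} (1988), 309--316.

\bibitem[Sch1]{sch93} G.~Schumacher, \emph{The curvature of the Petersson-Weil metric on the moduli space of K\"ahler-Einstein manifolds}, Complex analysis and geometry, Plenum, 1993, 339--354.

\bibitem[Sch2]{sch12} G.~Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. \textbf{190} (2012), 1--56; arXiv:1201.2930.

\bibitem[Sch3]{sch17} G.~Schumacher, \emph{Moduli of canonically polarized manifolds, higher order Kodaira-Spencer maps, and an analogy to Calabi-Yau manifolds}, arXiv:1702.07628.

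\bibitem[Si]{siu} Y.-T.~Siu, \emph{Curvature of the Weil-Petersson metric in the moduli space of compact K\"ahler-Einstein manifolds of negative first Chern class}, Contributions to several complex variables, Aspects Math. \textbf{E9}, Vieweg, 1986, 261--298.

\bibitem[TY]{ty} W.-K.~To, S.-K.~Yeung, \emph{Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. \textbf{181} (2015), 547--586.

\bibitem[T]{tr} A.~Tromba, \emph{On a natural algebraic affine connection on the space of almost complex structures and the curvature of Teichm\"uller space with respect to its Weil-Petersson metric}, Manuscripta Math. \textbf{56} (1986), 475--497.

\bibitem[VZ1]{vz01} E.~Viehweg, K.~Zuo, \emph{On the isotriviality of families of projective manifolds over curves}, J. Algebraic Geom. \textbf{10} (2001), 781--799.

\bibitem[VZ2]{vz02} E.~Viehweg, K.~Zuo, \emph{Base spaces of non-isotrivial families of smooth minimal models}, Complex geometry (G\"ottingen, 2000), Springer, 2002, 279--328.

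\bibitem[VZ3]{vz03} E.~Viehweg, K.~Zuo, \emph{On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds}, Duke Math. J. \textbf{118} (2003), 103--150.

\bibitem[Wa]{wa} X.~Wang, \emph{Curvature of higher direct image sheaves and its application on negative-curvature criterion for the Weil-Petersson metric}, arXiv:1607.03265.

\bibitem[Wo]{wo} S.~Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. \textbf{85} (1986), 119--145.

\bibitem[Z]{zuo} K.~Zuo, \emph{On the negativity of kernels of Kodaira-Spencer maps on Hodge bundles and applications}, Asian J. Math. \textbf{4} (2000), 279--301.

\end{thebibliography}

\end{document}
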